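\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Irreducibility of reciprocal lacunary polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1965 Schinzel conjectured that, apart from cyclotomic factors, the factorization of $F(t^{n_1},\dots,t^{n_k})$ over $\Q$ always comes from a factorization in several variables. The conjecture is known when $F$ is not reciprocal. We prove it for every $F$, in any number of variables, whenever the gap between the two highest exponents is at least a fixed fraction of the size of $(n_1,\dots,n_k)$. In particular it holds for a set of exponent vectors of density one. We also give applications to factors of sparse polynomials and to degrees of pseudo-Anosov stretch factors.
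\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Whether an irreducible polynomial $F(t)$ stays irreducible after the substitution $t\mapsto t^e$ is decided by a classical theorem (see \cite{S00}).

\begin{theorem}[Capelli]\label{capelli}
Let $E$ be a field and $a\in E^*$. Then $t^e-a$ is reducible over $E$ if and only if either $a\in E^p$ for some prime $p\mid e$, or $4\mid e$ and $a\in-4E^4$.
\end{theorem}

This paper is about the same question in several variables. Let $F\in\Q[x_1^{\pm1},\dots,x_k^{\pm1}]$ and, for $n\in\Z^k$, put
\[
F(t^n)=F(t^{n_1},\dots,t^{n_k}).
\]
An irreducible $F$ is \emph{cyclotomic} if it divides $x^v-1$ for some nonzero $v\in\Z^k$, and \emph{reciprocal} if $F(x^{-1})$ is a unit times $F(x)$. For nonzero $h\in\Q[t^{\pm1}]$, let $\K h$ be what is left of $h$ once its cyclotomic factors are removed. For an integer matrix $M$, let $x\mapsto x^M$ be the monomial map with $(t^b)^M=t^{Mb}$. Finally let
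\[
W(n)=\min\{|v| : v\in\Z^k\setminus\{0\},\ \ip nv=0\}
\]
be the length of the shortest linear relation among the $n_i$, with $\min\emptyset=\infty$. A condition $W(n)\geq W_0$ removes only finitely many hyperplanes.

The following conjecture is from \cite{S65}; see also \cite{AS}.

\begin{conjecture}[Schinzel]\label{conj}
Let $F$ be irreducible and not cyclotomic. There are a finite set $\Omega$ of nonsingular integer $k\times k$ matrices and a number $W_0$ such that every $n\in\Z^k$ with $W(n)\geq W_0$ has the following property.
\begin{itemize}
\item[$(*)$] There are $M\in\Omega$ and $b\in\Z^k$ with $n=Mb$ such that, if $F(x^M)=P_1\cdots P_s$ is the factorization into irreducibles, then $\K P_1(t^b),\dots,\K P_s(t^b)$ are irreducible and pairwise coprime.
\end{itemize}
\end{conjecture}

\begin{theorem}[Schinzel, Bombieri--Zannier]
Conjecture \ref{conj} is true if $k=1$ or if $F$ is not reciprocal.
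\end{theorem}

The case $k=1$ is in \cite{S65}. In \cite{S69}, Schinzel described the non-reciprocal factors of $F(t^n)$ by developing a method of Ljunggren \cite{Lj}. The Bombieri--Zannier theorem on common factors of lacunary polynomials (\cite[Appendix]{S00}, \cite{BMZ}) disposes of the other factors when $F$ is not reciprocal. Amoroso and Sombra \cite{AS} proved an analogue over function fields, based on the toric Bertini theorem that originates in \cite{Z}.

Ljunggren's method replaces a factor by its reversal, so it gives no information about reciprocal factors. Some special reciprocal families are known to be irreducible, for instance those with a single root outside the unit circle. For a general reciprocal $F$ with $k\geq2$, the best results we know of are lower bounds for the degrees of the factors, coming from \cite{Dob79} and \cite{Dim}. They bound the number of factors, but do not give irreducibility. Many polynomials of geometric origin, such as A-polynomials and Teichm\"uller polynomials, are reciprocal; see \cite{GJ} for the resulting difficulty in the study of trace fields.

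To state our results we need two definitions.

\begin{definition}
Suppose $F$ has at least two terms and $n\in\R^k$. List the numbers $\ip nu$, $u\in\supp F$, in decreasing order with repetitions. We write $\gap_F(n)$ for the first minus the second.
\end{definition}

\begin{definition}
Let $F$ be irreducible, let $\X\subset\mathbb{G}_m^k$ be its zero locus, and let $\Q(\X)$ be the function field. We call $n\in\Z^k$ admissible for $F$ if
\begin{enumerate}
\item there are no prime $p$ and $v\in\Z^k\setminus p\Z^k$ with $p\mid\ip nv$ and $x^v\in\Q(\X)^p$;
\item there is no $v\in\Z^k\setminus2\Z^k$ with $4\mid\ip nv$ and $x^v\in-4\Q(\X)^4$.
\end{enumerate}
\end{definition}

For non-cyclotomic $F$, admissibility is a congruence condition on $n$, and it is automatic if $F(x^M)$ is irreducible for all nonsingular $M$ (Lemma \ref{kummer}). Our first main result says that Capelli's obstruction is the only one.

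\begin{theorem}\label{main1}
Let $F$ be irreducible and not cyclotomic, and let $\epsilon>0$. There is $W_0$ such that, for every $n\in\Z^k$ with
\begin{equation}\label{hyp}
W(n)\geq W_0\quad\text{and}\quad\gap_F(n)\geq\epsilon|n|,
\end{equation}
the polynomial $\K F(t^n)$ is irreducible over $\Q$ if and only if $n$ is admissible for $F$.
\end{theorem}

For example, fix an integer $a\neq0,\pm4$. Among the coprime pairs with $0<n_2\leq(1-\epsilon)n_1$, all but finitely many make the non-cyclotomic part of
\begin{equation}\label{example}
t^{n_1}+t^{n_2}+a+t^{-n_2}+t^{-n_1}
\end{equation}
irreducible. Our second main result gives the complete factorization.

\begin{theorem}\label{main2}
Let $F$ be irreducible and not cyclotomic. There is a finite set $\Omega$ depending only on $F$, and for each $\epsilon>0$ there is $W_0$, such that $(*)$ holds for every $n$ satisfying \eqref{hyp}.
\end{theorem}

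\begin{corollary}\label{density}
For every irreducible non-cyclotomic $F$, the conclusion $(*)$ of Schinzel's conjecture holds on a subset of $\Z^k$ of density one.
\end{corollary}

We do not prove Conjecture \ref{conj} in full. Replacing $n$ by $-n$, one may use the gap at either end. What remains open is the case where $F$ is reciprocal and both end gaps are $o(|n|)$, as in $t^NP(t)+t^{\deg P}P(1/t)$ with $P$ fixed.

\subsection{Sparse polynomials and stretch factors}
The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. The next statement needs no assumption on linear relations among the exponents.

\begin{corollary}\label{sparse}
Given $L$ and $\epsilon>0$, there is $L'$ with the following property. Let $h\in\Z[t]$ have length at most $L$, and suppose its two highest exponents differ by at least $\epsilon\deg h$. Then every non-cyclotomic irreducible factor of $h$ in $\Z[t]$, multiplied by a suitable product of cyclotomic polynomials, has length at most $L'$.
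\end{corollary}

The gap condition arises naturally in topology. Let $\mathcal M$ be a fibered hyperbolic $3$-manifold with $b_1(\mathcal M)=k\geq2$, and identify $H^1(\mathcal M;\Z)$ with $\Z^k$. For an integral class $\phi$ in an open fibered cone, let $\lambda(\phi)>1$ be its stretch factor.

\begin{theorem}[McMullen \cite{Mc}]\label{mcm}
Each open fibered cone has a Teichm\"uller polynomial $\Theta\in\Z[x_1^{\pm1},\dots,x_k^{\pm1}]$ such that $\lambda(\phi)$ is the largest root of $\Theta(t^\phi)$ for integral $\phi$ in the cone, and $\max_{u,u'\in\supp\Theta}\ip\phi{u-u'}$ is a linear function of $\phi$ on the cone.
\end{theorem}

\begin{corollary}\label{stretch}
Let $\mathcal C$ be the cone over a compact subset of an open fibered cone. There are finitely many linear forms $\ell_i$ such that every nonzero integral $\phi\in\mathcal C$ satisfies
\[
[\Q(\lambda(\phi)):\Q]=\ell_i(\phi)+O\big(|\phi|/W(\phi)\big)
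\]
for some $i$. If $\Theta(x^M)$ is irreducible for all nonsingular $M$, then $\K\Theta(t^\phi)$ is, up to a unit, the minimal polynomial of $\lambda(\phi)$ for all such $\phi$ outside finitely many hyperplanes.
\end{corollary}

When $k=2$ and $\phi$ is primitive, the error term is $O(1)$.

\subsection{Key idea}
In \cite{J}, Jeon compares Dehn fillings through the points $(t^{-q},t^p)$ at which one-parameter subgroups meet the A-polynomial variety. These points have bounded height. One extra equation turns such a point into an unlikely intersection, and the method of Bombieri--Masser--Zannier then places it on an anomalous subvariety. What looked like a numerical accident must therefore have a geometric cause.

We use this idea to compare two irreducible factors $f,f'$ of $\K F(t^n)$. Let $N$ be the degree of $F(t^n)$. A root $\alpha$ of $f$ gives a point $\alpha^n\in\X$ of bounded height, the analogue of a Dehn filling point. If one more equation of degree at most $N^\delta$ holds at this point, we show that it holds on a whole subvariety, which also passes through the points coming from $f'$ (Theorem \ref{zero}). Thus equations of small degree cannot tell $f$ from $f'$.

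A lattice point argument turns this into a numerical statement: the averages of $\alpha^m$ over the roots of $f$ and of $f'$ agree up to a negative power of $N$, even when $m$ is as large as $N$. So if $f$ carries a proportion $\theta$ of the roots, its power sums are close to $\theta$ times those of $\K F(t^n)$. On the other hand, the $m$-th power sum satisfies a congruence modulo $m$, and for $m$ of size $N$ the modulus exceeds the error. This forces $\theta=1$.

The lattice point argument is an elementary, quantitative form of the variational principle behind the equidistribution theorems of \cite{SUZ,Y,DM}. Congruences between power sums were applied to algebraic integers near the unit circle by Dobrowolski \cite{Dob78} and Dimitrov \cite{Dim}.

\subsection{Outline of the paper}
Section \ref{background} collects known theorems and their immediate consequences. Section \ref{prelim} contains the intersection estimate, the comparison of traces, and three auxiliary lemmas. In Section \ref{secI} we prove that admissibility implies irreducibility, which is the main step. The converse, Theorem \ref{main2} and the corollaries are deduced in Section \ref{secII}.

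\section{Background}\label{background}
\subsection{Conventions}
Until the end of Section \ref{secI}, $F$ is irreducible and not cyclotomic, with coprime integer coefficients. Implied constants, and constants named $C$, depend only on $F$ and $\epsilon$ unless we say otherwise. The degree of a Laurent polynomial in several variables is the largest $\ell^1$-norm of an exponent. In one variable it is the highest exponent minus the lowest.

In Sections \ref{background} and \ref{prelim}, whenever $h$ appears, $n$ satisfies $\gap_F(n)\geq\epsilon|n|$ and $W(n)$ exceeds the diameter of $\supp F$. Then $F(t^n)$ is a power of $t$ times
\begin{equation}\label{h}
h(t)=\sum_{i=0}^Tc_it^{N-g_i},\qquad0=g_0<g_1<\dots<g_T=N,
\end{equation}
where the $c_i$ are the coefficients of $F$. We put $g=g_1=\gap_F(n)$, so that $g\asymp N\asymp|n|$. By the Vandermonde determinant, each root of $h$ has multiplicity at most $T$.

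\subsection{Height and degree}
\begin{theorem}[Dimitrov \cite{Dim}]\label{dim}
A nonzero algebraic integer of degree $d$ which is not a root of unity has a conjugate of modulus at least $2^{1/(4d)}$.
\end{theorem}

The first part of the next lemma is the bounded height property of the points $\alpha^n$, stated place by place.

\begin{lemma}\label{degree}
Every root $\alpha$ of $h$, in $\C$ or in $\overline{\Q}_p$ respectively, satisfies
\begin{equation}\label{roots}
|\alpha|^g\leq\sum_i|c_i|,\qquad|\alpha|_p^g\leq|c_0|_p^{-1}.
\end{equation}
There is $\kappa=\kappa(F,\epsilon)>0$ such that each non-cyclotomic irreducible factor of $h$ has degree at least $\kappa N$.
\end{lemma}
\begin{proof}
The bounds follow from $c_0=-\sum_{i\geq1}c_i\alpha^{-g_i}$. Let $\alpha$ have degree $d$ and not be a root of unity. If $\alpha$ is integral, compare \eqref{roots} with Theorem \ref{dim}. Otherwise some conjugate has $|\alpha|_p\geq p^{1/d}$ for some $p$, and \eqref{roots} gives $d\geq g/\ord_pc_0$.
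\end{proof}

\subsection{Torsion points}
\begin{theorem}[Laurent \cite{La}]\label{laurent}
The torsion points of a subvariety of $\mathbb{G}_m^k$ lie in finitely many torsion cosets contained in that subvariety.
\end{theorem}

\begin{lemma}\label{cyc}
If $W(n)$ is large, the roots of unity among the roots of $h$ have order $O(N/W(n))$, and their number, with multiplicity, is $O(N/W(n))$.
\end{lemma}
\begin{proof}
Since $F$ is not cyclotomic, $\X$ contains no torsion coset of codimension one. By Theorem \ref{laurent} there are finitely many pairs of independent vectors $u,u'\in\Z^k$ such that each torsion point of $\X$ satisfies $x^u=x^{u'}=1$ for one of the pairs. A root of unity that is a root of $h$ thus has order dividing one of the numbers $l=\gcd(\ip nu,\ip n{u'})$. The nonzero integer vector $(\ip n{u'}u-\ip nuu')/l$ is orthogonal to $n$, so $l\ll N/W(n)$.
\end{proof}

\subsection{Isogenies}
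\begin{lemma}\label{kummer}
There is $q\geq1$ such that the admissibility of $n\in\Z^k$ depends only on $n$ modulo $q$. There is a finite set $\Omega_F$ of nonsingular matrices such that $F(x^M)$ is reducible for each $M\in\Omega_F$, and each non-admissible $n$ lies in $M\Z^k$ for some $M\in\Omega_F$.
\end{lemma}
\begin{proof}
The monomials form a subgroup $\Gamma_0\cong\Z^k$ of $\Q(\X)^*$, because $F$ is not cyclotomic. Let $\Gamma$ be the group of elements of $\Q(\X)^*$ having a positive power in $\Gamma_0$. These are units in the normalization of $\Z[x^{\pm1}]/(F)$, so $\Gamma$ is finitely generated \cite[Ch.~2, \S7]{Lang}. Hence $\Gamma/\Gamma_0$ is finite. If $v\notin p\Z^k$ and $x^v$ is a $p$-th power, then $p$ divides $[\Gamma:\Gamma_0]$. So we can take $q=4[\Gamma:\Gamma_0]$.

A failure of admissibility is witnessed by a pair $(e,v)$ with $e=p$ or $e=4$. Only $v$ modulo $e$ matters, so finitely many pairs suffice. For each pair choose $M$ with $M\Z^k=\{n:e\mid\ip nv\}$. The isogeny $x\mapsto x^M$ adjoins an $e$-th root of $x^v$. The preimage of $\X$ is therefore reducible by Theorem \ref{capelli}.
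\end{proof}

\section{Preliminary Results}\label{prelim}
\subsection{Unlikely intersections}
A one-parameter subgroup is not expected to meet a variety of codimension two. The next lemma is the B\'ezout step of the Bombieri--Masser--Zannier method (cf.\ \cite{BMZ}), with the dependence on the degrees recorded.

\begin{lemma}\label{bezout}
Let $l\geq2$, let $a\in\Z^l$ be nonzero, and let $P,G\in\Q[x_1^{\pm1},\dots,x_l^{\pm1}]$ be coprime with $P(t^a)\neq0$. If $\alpha\in\overline{\Q}^*$ and $P(\alpha^a)=G(\alpha^a)=0$, then
\[
[\Q(\alpha):\Q]\cdot W(a)\ll_l|a|\deg P\deg G.
\]
\end{lemma}
\begin{proof}
Let $e$ be the gcd of the entries of $a$, and let $z=\alpha^a$. The lattice $a^\perp\cap\Z^l$ has covolume $|a|/e$. By Minkowski's second theorem it contains independent vectors $w_1,\dots,w_{l-1}$ with $\prod|w_i|\ll_l|a|/e$.

Start with a $\Q$-irreducible component of $\{P=G=0\}$ through $z$. It has dimension $l-2$ and degree $\ll_l\deg P\deg G$. As long as the current variety has positive dimension, some $x^{w_i}-1$ does not vanish on it. Otherwise the variety would be the subgroup $\{t^a\}$, on which $P$ does not vanish. Intersect with this hypersurface and keep a $\Q$-component through $z$.

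After $l-2$ steps, with distinct indices $i$, we reach the Galois orbit of $z$. One $w_i$ was not used, and it has length at least $W(a)$. By B\'ezout's theorem,
\[
[\Q(z):\Q]\ll_l\frac{|a|\deg P\deg G}{e\,W(a)}.
\]
Finally $\alpha^e\in\Q(z)$, so $[\Q(\alpha):\Q(z)]\leq e$.
\end{proof}

\subsection{Comparison of traces}
\begin{lemma}\label{trace}
Let $f,f'\in\Q[t]$ be coprime irreducible polynomials of degrees $d,d'$ with $d+d'\leq N$. Let $V\subset\Q[t]/(ff')$ be a subspace with basis $v_1,\dots,v_r$, $r\geq1$, and let $y\in\Q[t]/(ff')$. Suppose that $A,\eta>0$ and a positive integer $B$ satisfy the following at every root $\alpha$ of $ff'$:
\begin{enumerate}
\item $|v_i(\alpha)|\leq B$, and $Bv_i(\alpha)$ is an algebraic integer;
\item no nonzero element of $V$ vanishes at $\alpha$;
\item $|y(\alpha)|\leq A$, and $\dim(V+yV)\leq(1+\eta)r$.
\end{enumerate}
Then
\[
\Big|\frac1d\sum_{f(\alpha)=0}y(\alpha)-\frac1{d'}\sum_{f'(\alpha)=0}y(\alpha)\Big|\leq4A\sqrt{\eta\log(NB^2)}.
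\]
\end{lemma}
\begin{proof}
Let $Z$ be the set of complex roots of $ff'$, and put $w=(\re y)/A$ on $Z$. For $\rho\in\R$, give $\C^Z$ the inner product
\[
(a,b)_\rho=\sum_{\alpha\in Z}a(\alpha)\overline{b(\alpha)}e^{\rho w(\alpha)}.
\]
The Gram matrix of $v_1,\dots,v_r$ is positive definite, and it is real because $w(\bar\alpha)=w(\alpha)$. Let $D(\rho)$ be the logarithm of its determinant, and let $\Pi$ be the orthogonal projection onto $V\otimes\C$. We regard functions on $Z$ as multiplication operators. Differentiating twice gives
\[
D''(\rho)=\tr(\Pi w^2\Pi)-\tr\big((\Pi w\Pi)^2\big)=\|(1-\Pi)w\Pi\|^2,
\]
where $\|\cdot\|$ is the Hilbert--Schmidt norm.

The operator $(1-\Pi)y\Pi$ has rank at most $\eta r$ and operator norm at most $A$. Hence $\|(1-\Pi)y\Pi\|^2\leq\eta rA^2$. This quantity equals $\tr(\Pi|y|^2\Pi)-\|\Pi y\Pi\|^2$, which does not change when $y$ is replaced by its adjoint $\bar y$. It follows that $D''\leq\eta r$. By Hadamard's inequality, $D(0)\leq r\log(NB^2)$. With $\tau=D'(0)/r$ we get
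\[
D(\rho)/r\leq\log(NB^2)+\tau\rho+\eta\rho^2/2.
\]

By Minkowski's theorem there is a nonzero $G\in\sum\Z v_i$ with $(G,G)_\rho\leq re^{D(\rho)/r}$. By (1) and (2), the product of $|G(\alpha)|$ over the roots of $f$ is at least $B^{-d}$. Let $w_f$ be the mean of $w$ over these roots. A sum of positive numbers is at least their geometric mean, so $(G,G)_\rho\geq B^{-2}e^{\rho w_f}$. Since $r\leq N$,
\[
\rho(w_f-\tau)\leq2\log(NB^2)+\eta\rho^2/2\qquad\text{for all }\rho\in\R.
\]
Optimizing in $\rho$ gives $|w_f-\tau|\leq2\sqrt{\eta\log(NB^2)}$. The same holds for $f'$, with the same $\tau$. The two sums in the statement are real, so the lemma follows.
\end{proof}

\subsection{Miscellaneous Lemmas}
For $f\in\Q[t]$ and $m\geq1$, let $S_f(m)$ be the sum of the $m$-th powers of the roots of $f$, with multiplicity. Put
\[
b_f(m)=\frac1m\sum_{e\mid m}\mu(e)S_f(m/e),\qquad\text{so that}\qquad S_f(m)=\sum_{l\mid m}l\,b_f(l).
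\]
Both are additive under multiplication of polynomials. For the $j$-th cyclotomic polynomial, $b(m)=0$ unless $m\mid j$. For monic $f\in\Z[t]$, the classical Gauss congruences say that $b_f(m)\in\Z$. We need a version that allows denominators.

\begin{lemma}\label{gauss}
There is a positive integer $Q\ll1$ such that $Q^{\lceil m/N\rceil}b_f(m)\in\Z$ for every divisor $f\in\Q[t]$ of $h$ and every $m\geq1$.
\end{lemma}
\begin{proof}
Write $\prod_\alpha(1-\alpha z)=\prod_{j\geq1}(1-w_jz^j)$ in $\Q[[z]]$, where $\alpha$ runs over the roots of $f$. Each $w_j$ is a homogeneous integer polynomial of degree $j$ in the roots. So $|w_j|_p\leq|c_0|_p^{-j/g}$ by \eqref{roots}. Logarithmic differentiation gives $S_f(m)=\sum_{j\mid m}jw_j^{m/j}$, and hence
\[
b_f(m)=\sum_{ij=m}\mathfrak m_i(w_j),\qquad\text{where}\quad\mathfrak m_i(w)=\frac1i\sum_{e\mid i}\mu(e)w^{i/e}.
\]
The necklace polynomial $\mathfrak m_i$ is integer-valued, so it maps $\Z_p$ to $\Z_p$. If $w_j\notin\Z_p$, then $p\mid c_0$ and $j\geq g/\ord_pc_0$. In that case $i\ll m/N$, and
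\[
|\mathfrak m_i(w_j)|_p\leq i\,|c_0|_p^{-m/g}\leq p^{O(m/N)}.
\]
A fixed power of $|c_0|$ therefore serves as $Q$.
\end{proof}

The next lemma is the usual discriminant argument (cf.\ \cite{Bi}).

\begin{lemma}\label{energy}
If all roots of $h$ are algebraic integers and $f\in\Q[t]$ divides $h$, then
\[
\sum_{m\leq N}\frac{|S_f(m)|^2}m\ll N\log(2N).
\]
\end{lemma}
\begin{proof}
As $f$ is a product of at most $T$ squarefree polynomials, we may assume it is squarefree. By \eqref{roots} there is $r=e^{-C/N}$ such that $z_i=r\alpha_i$ has modulus at most $e^{-1/N}$ for each root $\alpha_i$. Then
\[
\sum_{m\geq1}\frac{r^{2m}|S_f(m)|^2}m=-\sum_{i,j}\log|1-z_i\bar z_j|.
\]
The diagonal terms contribute $O(N\log(2N))$. For $i\neq j$ we have $|1-z_i\bar z_j|\geq r|\alpha_i-\alpha_j|$, and $\prod_{i\neq j}|\alpha_i-\alpha_j|\geq1$. So the other terms contribute at most $CN$. Finally $r^{2m}\gg1$ for $m\leq N$.
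\end{proof}

For a vector $\xi$, put $\partial_\xi=\sum\xi_ix_i\,\partial/\partial x_i$.

\begin{lemma}\label{coprime}
Suppose the Newton polytope of $F$ has dimension $k$. If $E$ is a field of characteristic zero and $\xi\in E^k$ is nonzero, then $F$ and $\partial_\xi F$ are coprime over $E$.
\end{lemma}
\begin{proof}
The absolutely irreducible factors of $F$ are distinct and Galois conjugate. Their Newton polytopes are thus translates of one another, and have dimension $k$. If such a factor $P$ divides $\partial_\xi F$, then it divides $\partial_\xi P$. Comparing Newton polytopes, $\partial_\xi P$ is a constant multiple of $P$. So $\ip\xi\cdot$ is constant on $\supp P$, which forces $\xi=0$.
\end{proof}

\section{Main Result I}\label{secI}
In this section we prove the ``if'' part of Theorem \ref{main1}.

\subsection{A minimal counterexample}
After a unimodular change of variables and multiplication by a monomial, $F$ involves only $x_1,\dots,x_j$ and has a $j$-dimensional Newton polytope. Admissibility and \eqref{hyp} pass to $(n_1,\dots,n_j)$, with adjusted constants. So we may assume $j=k$. If $k=1$, the assertion is Theorem \ref{capelli}. From now on $k\geq2$, and we put
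\[
\gamma=\frac1{k(k+4)},\qquad\delta=\frac\gamma4.
\]

Call $n$ \emph{bad} if $F(t^n)$ has at least two non-cyclotomic irreducible factors, counted with multiplicity. By Lemma \ref{cyc} there is always at least one such factor when $W_0$ is large. Let $\mathcal S(W_0)$ be the set of admissible $n$ with
\begin{equation}\label{S}
W(n)\geq W_0,\qquad\frac{\gap_F(n)}{|n|}\geq\epsilon-|n|^{-\gamma}.
\end{equation}
It is enough to show that $\mathcal S(W_0)$ has no bad element for large $W_0$.

Suppose this fails. For a sequence $W_0\to\infty$, choose a \emph{shortest} bad vector $n\in\mathcal S(W_0)$. All assertions below are for sufficiently late terms of this sequence, and we pass to subsequences freely. Since $|n|\geq W(n)$, we have $N\to\infty$, and the earlier lemmas apply with $\epsilon/2$ in place of $\epsilon$.

\begin{lemma}\label{content}
The gcd $e$ of the entries of $n$ is $O(1)$.
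\end{lemma}
\begin{proof}
Write $n=en_0$ and assume $e>1$. For every $e'\mid e$, the vector $e'n_0$ lies in $\mathcal S(W_0)$. By minimality, $f_0=\K F(t^{n_0})$ is irreducible, while $f_0(t^e)$ is not. Let $\beta$ be a root of $f_0$. By Theorem \ref{capelli} and minimality, either $e=4$, or $e$ is prime and $\beta$ is an $e$-th power in $\Q(\beta)$. In the second case $h$ has a non-cyclotomic factor of degree $\deg f_0\leq N/e$. So $e\leq1/\kappa$ by Lemma \ref{degree}.
\end{proof}

\subsection{Equations of small degree}
\begin{theorem}\label{zero}
Let $\alpha,\alpha'$ be roots of $h$ that are not roots of unity, and let $1\leq m\leq N\log N$. If $G\in\Q[x_1^{\pm1},\dots,x_k^{\pm1},y^{\pm1}]$ has degree at most $N^\delta$, then
\[
G(\alpha^n,\alpha^m)=0\quad\Longrightarrow\quad G(\alpha'^n,\alpha'^m)=0.
\]
\end{theorem}
\begin{proof}
Both $\alpha$ and $\alpha'$ have degree at least $\kappa N$. We distinguish three cases.

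\medskip
(1) \emph{The vector $(n,m)\in\Z^{k+1}$ has $W(n,m)>N^{\gamma/2}$.} If $F\nmid G$, Lemma \ref{bezout} gives $N^{1+\gamma/2}\ll N^{1+\delta}\log N$, which is false. So $F\mid G$, and we are done.

\medskip
(2) \emph{$W(n,m)\leq N^{\gamma/2}$ and $W(n)\geq N^\gamma$.} There is a primitive vector $(v,e)\in\Z^{k+1}$ of length at most $N^{\gamma/2}$ with $\ip nv=em$ and $e>0$. Since $n$ is admissible, Theorem \ref{capelli} shows that $y^e-x^v$ is irreducible over $\Q(\X)$.

Multiply $G$ by a power of $y$ to make it a polynomial in $y$, and let $R(x)$ be its resultant with $y^e-x^v$ with respect to $y$. Then $R(\alpha^n)=0$ and $\deg R\ll N^{3\gamma/4}$. If $F\nmid R$, Lemma \ref{bezout} gives $N^{1+\gamma}\ll N^{1+3\gamma/4}$, which is false. Hence $y^e-x^v$ divides $G$ in $\Q(\X)[y]$. As it is monic, $G$ lies in the ideal $(F,y^e-x^v)$. So $G$ vanishes at $(\alpha'^n,\alpha'^m)$.

\medskip
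(3) \emph{$W(n)<N^\gamma$.} We enlarge the one-parameter subgroup to a two-dimensional one.

By Lemma \ref{content}, the orthogonal projection of $\Z^k$ to $n^\perp$ has covolume $O(1/N)$. So some integer vector not parallel to $n$ lies within $O(N^{-1/(k-1)})$ of the line $\R n$. Multiply it by a positive integer at most $N^\gamma$, chosen by Dirichlet's theorem. Since $1/(k-1)>(k+4)\gamma$, we obtain $n'\in\Z^k\setminus\R n$, $m'\in\Z$ and $\vartheta\in\R$ with
\begin{equation}\label{dirichlet}
|n'-\vartheta n|\ll N^{-(k+3)\gamma},\qquad|m'-\vartheta m|\leq N^{-\gamma}.
\end{equation}
Put
\[
H(t,s)=F(t^ns^{n'}),\qquad\widetilde G(t,s)=G(t^ns^{n'},t^ms^{m'}).
\]
Let $H_1$ and $H_2$ be $\Q$-irreducible factors of $H$ vanishing at $(\alpha,1)$ and $(\alpha',1)$ respectively.

Apply the area-preserving shear $(a,b)\mapsto(a,b-\vartheta a)$. By \eqref{dirichlet}, the Newton polygon of $H$ then fits in an axis-parallel rectangle with sides $O(N)$ and $O(N^{-\gamma})$, and so does that of $H_1$. The Newton polygon of $\widetilde G$ fits in one with sides $O(N^{1+\delta}\log N)$ and $O(N^{\delta-\gamma})$. By Bernstein's theorem \cite{Be}, the number of isolated solutions of $H_1=\widetilde G=0$ in $(\C^*)^2$ is at most the mixed area of the polygons, which is
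\[
O(N^{1+\delta-\gamma}\log N)=o(N).
\]
But all conjugates of $(\alpha,1)$ are solutions. Hence $H_1\mid\widetilde G$. If $H_1$ and $H_2$ are associates, the theorem follows.

Suppose they are not. We will find a shorter bad vector in $\mathcal S(W_0)$. The lattice $\Lambda=\Z n+\Z n'$ has covolume $O(N^{1-(k+3)\gamma})$, and its nonzero vectors have length at least $1$. So it has a basis $e_1,e_2$ with $|e_i|\ll N^{1-(k+3)\gamma}$. Let $q$ be as in Lemma \ref{kummer}, and let $n_*$ be a point of $n+q\Lambda$ nearest to $N^{-\gamma}n$.

Let $J-1$ be the number of nonzero $v\in\Z^k$ with $|v|<W_0$. Then $J\ll N^{k\gamma}$, because $W_0\leq W(n)<N^\gamma$. None of these $v$ is orthogonal to $n$. So each is orthogonal to at most $J$ of the $J^2$ points $n_*+q(ie_1+je_2)$, $0\leq i,j<J$. One of these points, $n''=an+bn'$, therefore satisfies
\begin{equation}\label{shorter}
W(n'')\geq W_0,\qquad n''\equiv n\pmod q,\qquad n''=N^{-\gamma}n+O(N^{1-3\gamma}).
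\end{equation}
It is admissible, and $|n''|\asymp N^{1-\gamma}$. The function $\gap_F$ is positively homogeneous and Lipschitz, so
\[
\frac{\gap_F(n'')}{|n''|}\geq\epsilon-O(N^{-\gamma})\geq\epsilon-|n''|^{-\gamma}.
\]
Thus $n''\in\mathcal S(W_0)$.

It remains to see that $n''$ is bad. For real $a_1,b_1$, let $\omega_i(a_1n+b_1n')$ be the maximum minus the minimum of the linear form $(a_1,b_1)$ on $\supp H_i$. Then $\omega_i$ is a seminorm on $\Lambda\otimes\R$. Since $H_i\mid H$, we have $\omega_i(u)\ll|u|$. Also $\omega_i(n)\geq\kappa N$, because $H_i(t,1)$ is nonzero and vanishes at $\alpha$ or $\alpha'$. By \eqref{shorter}, $\omega_i(n'')\gg|n''|$.

The terms of $F$ have distinct exponents in $F(t^{n''})$. So the initial forms of $H$ in the directions $\pm(a,b)$ are monomials, and the same is true for $H_i$. Hence $H_i(t^a,t^b)$ has degree $\omega_i(n'')\gg|n''|$. The product $H_1(t^a,t^b)H_2(t^a,t^b)$ divides $F(t^{n''})$, whose cyclotomic part has degree $O(|n''|/W_0)$ by Lemma \ref{cyc}. So each $H_i(t^a,t^b)$ has a non-cyclotomic factor, and $n''$ is bad. This contradicts the minimality of $n$.
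\end{proof}

\subsection{Power sums}
\begin{lemma}\label{compare}
Let $f,f'$ be irreducible factors of $\K h$. For $1\leq m\leq N\log N$,
\[
\Big|\frac{S_f(m)}{\deg f}-\frac{S_{f'}(m)}{\deg f'}\Big|\ll C^{m/N}N^{-\delta/3}.
\]
\end{lemma}
\begin{proof}
We may assume $f$ and $f'$ are coprime. For $R\geq0$, let $V_R\subset\Q[t]/(ff')$ be the span of the monomials $t^j$ such that
\[
0\leq j<N\quad\text{and}\quad j=\ip{(n,m)}v\ \text{ for some }v\in\Z^{k+1}\text{ with }|v|_1\leq R.
\]
These spaces increase with $R$, and $1\leq\dim V_R\leq N$.

If $j\geq N$, then \eqref{h} lets us replace $t^j$ by $-c_0^{-1}\sum_{i\geq1}c_it^{j-g_i}$. The new exponents are nonnegative and smaller by at least $g$. The vector $v$ changes by $O(1)$, since each $g_i$ equals $\ip n{u-u'}$ with $u,u'\in\supp F$. An exponent below $N+m$ is thus brought into $[0,N)$ in $O(\log N)$ rounds. So there is a positive integer $\ell\ll\log N$ with
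\[
t^mV_R\subset V_{R+\ell}\qquad\text{for all }R.
\]
Consider the ratios $\dim V_{R+\ell}/\dim V_R$ for $R=0,\ell,2\ell,\dots$ up to $N^\delta$. Their product is at most $N$. So one of them is at most $1+\eta$, with $\eta\ll N^{-\delta}\log^2N$.

Apply Lemma \ref{trace} to this $V_R$, with a basis of monomials and with $y=t^m$. By \eqref{roots} we can take $B\ll1$ and $A=C^{m/N}$. Each element of $V_R$ is $G(t^n,t^m)$ for some $G$ of degree at most $N^\delta$. By Theorem \ref{zero}, if it vanishes at one root of $ff'$ then it vanishes at all of them, and so it is zero. This is hypothesis (2), and the lemma follows.
\end{proof}

Fix an irreducible factor $f$ of $\K h$. Since $n$ is bad,
\[
\theta=\frac{\deg f}{\deg\K h}\in[\kappa,1-\kappa].
\]
The congruences now upgrade Lemma \ref{compare} to an exact identity.

\begin{lemma}\label{exact}
There are a constant $\sigma>0$ and a rational number $\theta_0\in(0,1)$ with denominator $O(1)$ such that
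\[
b_f(m)=\theta_0b_h(m)\qquad\text{for }\ g\leq m\leq N_1:=\lfloor\sigma N\log N\rfloor.
\]
\end{lemma}
\begin{proof}
Summing Lemma \ref{compare} over the factors $f'$, weighted by degree and multiplicity, gives $|S_f(m)-\theta S_{\K h}(m)|\ll C^{m/N}N^{1-\delta/3}$. By Lemma \ref{cyc}, the cyclotomic factors of $h$ have order less than $g$. So $b_{\K h}(m)=b_h(m)$ for $m\geq g$. By the divisor bound and \eqref{roots}, for $g\leq m\leq N\log N$ we have
\begin{equation}\label{approx}
|b_f(m)-\theta b_h(m)|\leq C^{m/N}N^{-\delta/3+o(1)},\qquad|b_h(m)|\leq C^{m/N}N^{o(1)}.
\end{equation}

Newton's identities give $S_h(m)=0$ for $1\leq m<g$, and $S_h(g)=-gc_1/c_0$. Thus $b_h(g)=-c_1/c_0$. Put $\theta_0=b_f(g)/b_h(g)$. It has bounded denominator by Lemma \ref{gauss}, and $|\theta-\theta_0|\leq N^{-\delta/3+o(1)}$ by \eqref{approx}. In particular $0<\theta_0<1$.

The first bound in \eqref{approx} now holds with $\theta_0$ in place of $\theta$. By Lemma \ref{gauss}, the rational number $b_f(m)-\theta_0b_h(m)$ has denominator $O(Q^{m/N})$. It therefore vanishes when $(CQ)^{m/N}\leq N^{\delta/6}$. This is the case for $m\leq\sigma N\log N$ if $\sigma$ is small.
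\end{proof}

\noindent{\bf Remark.} If $c_0,c_1\in\{\pm1\}$, then $\theta_0$ is an integer and we already have a contradiction. In general, integrality alone cannot finish the proof, as the example $\sqrt{1-4z}\in\Z[[z]]$ suggests. We will use the growth of the power sums instead.

\subsection{End of the proof}
Pass to a subsequence on which $\theta_0$ is constant. Implied constants may now depend on the chosen sequence. For a root $\alpha$ of $h$, put $\nu_\alpha=\ord_\alpha f-\theta_0\ord_\alpha h$. Note that
\begin{equation}\label{nu}
\nu_\alpha\in\{1-\theta_0,\,-\theta_0\}\qquad\text{if $\alpha$ is a simple root of $h$.}
\end{equation}
Summing over distinct roots, define
\[
S(m)=\sum_\alpha\nu_\alpha\alpha^m,\qquad\beta(l)=b_f(l)-\theta_0b_h(l),\qquad S^\flat(m)=\sum_{l\mid m,\ l<g}l\,\beta(l).
\]
Lemma \ref{exact} says that
\begin{equation}\label{flat}
S(m)=S^\flat(m)\qquad(1\leq m\leq N_1).
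\end{equation}
We show that this is impossible. There are two cases.

\medskip
(1) \emph{Some root of $h$ is not an algebraic integer.} We may assume that, for a fixed prime $p$, there is a root $\alpha\in\overline{\Q}_p$ with $|\alpha|_p>1$. Then
\begin{equation}\label{padic}
p^{1/N}\leq|\alpha|_p\leq C^{1/N}.
\end{equation}
We claim that $|h'(\alpha)|_p\gg1$, where $h'$ is the derivative.

Two terms of $h(\alpha)$ have the same valuation. So there is a nonzero $u\in\supp F-\supp F$ for which $a=\ip nu\ord_p\alpha$ is a bounded nonzero integer. We may take $u$ and $a$ to be constant along the sequence. Let $v\in\Z^k$ be fixed and not parallel to $u$. The number $a'=\ip nv\ord_p\alpha$ is bounded by \eqref{padic}. It is eventually not an integer, since otherwise $av-a'u$ would be a bounded nonzero integer vector orthogonal to $n$.

By a unimodular change of variables, assume that $u$ lies on the first coordinate axis. Assume also that $n$ converges in $\Z_p^k$ to some $\xi$. By Lemma \ref{content}, $\xi\neq0$. By Lemma \ref{coprime}, we can eliminate $x_1$ to get an identity of Laurent polynomials over $\Q_p$,
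\[
A_1F+A_2\,\partial_\xi F=R(x_2,\dots,x_k)\neq0.
\]
By the previous paragraph, the terms of $R(\alpha^n)$ have bounded and pairwise distinct valuations. So $|R(\alpha^n)|_p\gg1$, and hence $|\partial_\xi F(\alpha^n)|_p\gg1$. Since $n\to\xi$, also $|\partial_nF(\alpha^n)|_p\gg1$. This value is $h'(\alpha)$ times $\alpha^j$ with $|j|\ll N$, which proves the claim. In particular $\alpha$ is a simple root.

Write $h(t)/(t-\alpha)=\sum_{j<N}a_jt^j$. By \eqref{padic}, $|a_j|_p\ll1$. For $m=N_1-N$ we have
\[
\nu_\alpha\alpha^mh'(\alpha)=\sum_{j<N}a_jS(m+j)=\sum_{j<N}a_jS^\flat(m+j).
\]
By Lemma \ref{gauss}, the $\beta(l)$ with $l<g$ have a bounded common denominator. So the right side is $p$-adically bounded. By \eqref{nu}, \eqref{padic} and the claim, the left side has absolute value $\gg p^{m/N}$, which tends to infinity. This is a contradiction.

\medskip
(2) \emph{All roots of $h$ are algebraic integers.} We first bound $S^\flat$. The Cauchy--Schwarz inequality, the divisor bound and Lemma \ref{energy} give
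\[
\sum_{l<g}l\,\beta(l)^2\leq N^{o(1)}\sum_{l<g}\frac1l\sum_{j\mid l}S(j)^2\leq N^{o(1)}\sum_{j<g}\frac{S(j)^2}j\leq N^{1+o(1)}.
\]
In the same way, for each fixed $s_0>0$,
\begin{equation}\label{L2}
\sum_{m\geq1}S^\flat(m)^2e^{-s_0m/N}\leq N^{o(1)}\sum_{l<g}\frac Nl\,l^2\beta(l)^2\leq N^{2+o(1)}.
\end{equation}

On $|t|>1$, consider the meromorphic function
\[
\Psi(t)=\sum_\alpha\frac{\nu_\alpha\alpha}{t-\alpha}-\sum_{m\geq1}S^\flat(m)t^{-m}
\]
and the holomorphic function $\Xi(t)=t^{-N}h(t)\Psi(t)$. By \eqref{flat}, both are $O(t^{-N_1-1})$ at infinity. The first sum in $\Psi$ contributes to $\Xi$ a polynomial in $1/t$ of degree at most $N$. Therefore
\[
\Xi(t)=-\sum_{m>N_1}t^{-m}\sum_{i=0}^Tc_iS^\flat(m-g_i).
\]
By Parseval's identity and \eqref{L2}, uniformly for $s\geq s_0$,
\begin{equation}\label{small}
\int_0^{2\pi}|\Xi(e^{i\varphi+s/N})|^2\,d\varphi\ll\sum_{m>N_1-N}S^\flat(m)^2e^{-2s_0m/N}\leq N^{2-\sigma s_0+o(1)}.
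\end{equation}

Next we locate many simple roots of $h$ outside the unit circle. Assume $n/N\to\xi\in\R^k$, so that $\gap_F(\xi)>0$. For $\zeta$ in the unit torus $\mathbb T^k$, put $F_\zeta(w)=F(\zeta e^{w\xi})$. This entire function is nonzero, because one of its terms dominates as $\re w\to\infty$. By Theorem \ref{dim} and \eqref{roots}, $f$ has a root $e^{i\varphi+s/N}$ with $(\log2)/4\leq s\ll1$. Passing to a limit, we find $\zeta$ such that $F_\zeta$ has a zero with $\re w>0$. By Rouch\'e's theorem, this holds on a nonempty open set of $\zeta$.

For almost every $\zeta$, all zeros of $F_\zeta$ are simple. Indeed, the exceptional $\zeta$ lie in the image of $\{F=\partial_\xi F=0\}\times\C$ under $(z,w)\mapsto ze^{-w\xi}$. By Lemma \ref{coprime}, this image lies in a countable union of complex submanifolds of dimension at most $k-1$. Each of them meets $\mathbb T^k$ in a null set, since a nonzero holomorphic germ restricts to a nonzero real-analytic germ on $\mathbb T^k$.

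So there are $s_0>0$, a circle $\Gamma$ in the half-plane $\re w\geq s_0$, and a nonempty open set $U\subset\mathbb T^k$ with the following property. For $\zeta\in U$ and $N$ large, the function $w\mapsto F(\zeta e^{wn/N})$ has exactly one zero inside $\Gamma$, counted with multiplicity, and has modulus $\gg1$ on $\Gamma$.

Let $I=\{\varphi\in[0,2\pi]:e^{i\varphi n}\in U\}$. Since $W(n)\to\infty$, Weyl's criterion shows that $I$ has measure $\gg1$. For $\varphi\in I$, the curve $t=e^{i\varphi+w/N}$, $w\in\Gamma$, encloses a single simple root $\alpha$ of $h$, and $|t^{-N}h(t)|\gg1$ along it. The residue of $\Psi(t)\,dt/t$ at $\alpha$ is $\nu_\alpha$. So \eqref{nu} gives
\[
1\ll|\nu_\alpha|\ll\frac1N\int_\Gamma|\Xi(e^{i\varphi+w/N})|\,|dw|.
\]
Integrate over $\varphi\in I$, and apply the Cauchy--Schwarz inequality and \eqref{small}. We obtain $1\ll N^{-\sigma s_0/2+o(1)}$, a contradiction.

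\medskip
Hence $\mathcal S(W_0)$ contains no bad vector when $W_0$ is large. This proves the ``if'' part of Theorem \ref{main1}.\qed

\section{Main Result II}\label{secII}
We begin by checking that the hypotheses pass to factors.

\begin{lemma}\label{inherit}
Let $F$ be a Laurent polynomial with at least two terms, let $M$ be nonsingular, and let $P$ be an irreducible factor of $F(x^M)$. If $n=Mb$ with $b\in\Z^k\setminus\{0\}$ and $\gap_F(n)\geq\epsilon|n|$, then
\[
W(b)\asymp W(n)\qquad\text{and}\qquad\gap_P(b)\gg|b|,
\]
with constants depending on $F,M,\epsilon$. If $F$ is irreducible and not cyclotomic, then $P$ is not cyclotomic, and $\K P(t^b)$ has positive degree when $W(n)$ is large.
\end{lemma}
\begin{proof}
The transposes of $M$ and of its adjugate carry relations of $n$ to relations of $b$ and back. This gives the first assertion.

Consider the compact set of unit vectors $\xi$ with $\gap_F(M\xi)\geq\epsilon|M\xi|$. In each such direction the initial form of $F(x^M)$ is a monomial, and so is that of $P$. The continuous function $\gap_P$ is thus positive on this set, which gives the second assertion.

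If $F$ is irreducible, the isogeny maps $\{P=0\}$ onto $\X$. If $P$ were cyclotomic, $\X$ would therefore lie in a proper algebraic subgroup, and $F$ would be cyclotomic. The last assertion follows from Lemma \ref{cyc}.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{main1}]
If $n$ is not admissible, then $n=Mb$ for some $M$ in the finite set $\Omega_F$ of Lemma \ref{kummer}. The polynomial $F(x^M)$ has at least two irreducible factors. By Lemma \ref{inherit}, each contributes a non-cyclotomic factor to $F(t^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
First we bound the number of irreducible factors of $F(x^M)$ independently of $M$. Fix a unit vector $\xi$ with $\Q$-independent coordinates, and put $2\epsilon_0=\gap_F(\xi)>0$. Given $M$, choose $n\in M\Z^k$ with $n/|n|$ very close to $\xi$. Then $\gap_F(n)\geq\epsilon_0|n|$, and $W(n)$ is as large as we wish. By Lemma \ref{inherit}, each irreducible factor of $F(x^M)$ contributes a non-cyclotomic factor to $F(t^n)$. By Lemma \ref{degree}, there are at most $1/\kappa(F,\epsilon_0)$ of them.

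Now let $n$ be arbitrary. Start with $M$ the identity and $b=n$. Suppose $b$ is not admissible for some irreducible factor $P$ of $F(x^M)$. Then write $b=M'b'$ with $M'\in\Omega_P$, and replace $(M,b)$ by $(MM',b')$. Each step increases the number of irreducible factors, so the process stops after a bounded number of steps. Each step involves finitely many choices. So the final $M$ lies in a finite set $\Omega$ depending only on $F$.

At the end, $b$ is admissible for every irreducible factor $P_i$ of $F(x^M)$. Assume \eqref{hyp} with $W_0$ large. Then each $\K P_i(t^b)$ is irreducible, by Lemma \ref{inherit} and Theorem \ref{main1}. The $P_i$ are pairwise coprime, since isogenies are \'etale. For $k=1$ this finishes the proof. For $k\geq2$, a common root of two of the $\K P_i(t^b)$ would have degree $\gg|b|$ by Lemma \ref{degree}. Lemma \ref{bezout} would then give $W(b)\ll1$, which is excluded.
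\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
A vector with $\gap_F(n)<\epsilon|n|$ lies within $\epsilon|n|$ of one of the hyperplanes $(u-u')^\perp$, where $u\neq u'\in\supp F$. Such vectors have upper density $O_F(\epsilon)$. The vectors with $W(n)<W_0$ have density zero. Since $\Omega$ does not depend on $\epsilon$, we can let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sparse}]
Suppose there are polynomials $h_i$ with factors $f_i$ for which the least possible $L'$ tends to infinity. We may assume $h_i(0)\neq0$. After passing to a subsequence, $h_i=F(t^{n^{(i)}})$ for a fixed $F=a_0+a_1x_1+\dots+a_kx_k$, where $n^{(i)}$ lists the positive exponents of $h_i$.

By a diagonal argument, we may assume that each $v\in\Z^k$ is orthogonal either to almost all of the $n^{(i)}$ or to only finitely many. The vectors of the first kind form a subgroup. Write its orthogonal complement in $\Z^k$ as $A\Z^j$, where $A$ is a $k\times j$ matrix of rank $j$. For large $i$ we have $n^{(i)}=Ab^{(i)}$, with $W(b^{(i)})\to\infty$ and $\gap_{F(x^A)}(b^{(i)})\gg|b^{(i)}|$.

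By Lemma \ref{inherit}, Theorem \ref{main2} applies to each non-cyclotomic irreducible factor of $F(x^A)$. So, up to sign and a power of $t$, we have $f_i=\K P(t^b)$, where $P$ lies in a finite set of integer Laurent polynomials. Such $P(t^b)$ have bounded length, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stretch}]
The functions $\max_u\ip\phi u$ and $\max_u\ip\phi{-u}$, $u\in\supp\Theta$, are convex. By Theorem \ref{mcm} their sum is linear on the open fibered cone, so each is linear there. Hence the first maximum is attained at a single $u$, and $\gap_\Theta(\phi)\gg|\phi|$ on $\mathcal C$ by compactness.

The estimate is trivial when $W(\phi)$ is bounded, so let $W(\phi)$ be large. By Lemma \ref{inherit}, Theorem \ref{main2} applies to the non-cyclotomic irreducible factors of $\Theta$. So the minimal polynomial of $\lambda(\phi)$ is $\K P(t^b)$, where $b=M^{-1}\phi$ and $(M,P)$ lies in a finite set. The degree of $P(t^b)$ is $\ip b{u-u'}$ for some $u,u'\in\supp P$. By Lemma \ref{cyc}, its cyclotomic part has degree $O(|\phi|/W(\phi))$. This proves the first assertion. The second follows from Theorem \ref{main1} and Lemma \ref{kummer}.
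\end{proof}

\noindent{\bf Remark.} We finish by checking the example \eqref{example}. For $a\neq0,\pm4$, the curve $x+x^{-1}+y+y^{-1}+a=0$ has genus one. It has four points at infinity, where $(x,y)$ has orders $(\pm1,\pm1)$. Suppose $x^iy^j$ is a constant times a $p$-th power and $(i,j)\not\equiv(0,0)\pmod p$. Then $p$ divides $i\pm j$, so $p=2$ and $xy$ is a constant times a square. But $xy$ has degree two, and a curve of genus one has no function of degree one. So every $n$ is admissible, and Theorem \ref{main1} applies.

\begin{thebibliography}{99}
\bibitem{AS} F.~Amoroso, M.~Sombra, \emph{Factorization of bivariate sparse polynomials}, Acta Arith. 191 (2019).
\bibitem{Be} D.~N.~Bernstein, \emph{The number of roots of a system of equations}, Funct. Anal. Appl. 9 (1975).
\bibitem{Bi} Y.~Bilu, \emph{Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997).
\bibitem{BMZ} E.~Bombieri, D.~Masser, U.~Zannier, \emph{Anomalous subvarieties---structure theorems and applications}, IMRN (2007).
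\bibitem{DM} L.~DeMarco, N.~M.~Mavraki, \emph{Elliptic surfaces and intersections of adelic $\R$-divisors}, J. Eur. Math. Soc. 26 (2024).
\bibitem{Dim} V.~Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545. See also J.~McKee, C.~Smyth, \emph{Around the Unit Circle}, Springer (2021).
\bibitem{Dob78} E.~Dobrowolski, \emph{On the maximal modulus of conjugates of an algebraic integer}, Bull. Acad. Polon. Sci. 26 (1978).
\bibitem{Dob79} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).
\bibitem{GJ} S.~Garoufalidis, B.~Jeon, \emph{On the trace fields of hyperbolic Dehn fillings}, preprint (2021).
\bibitem{J} B.~Jeon, \emph{Rigidity in hyperbolic Dehn filling}, with an appendix by I.~Agol, arXiv:1910.11159.
\bibitem{Lang} S.~Lang, \emph{Fundamentals of Diophantine Geometry}, Springer (1983).
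\bibitem{La} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).
\bibitem{Lj} W.~Ljunggren, \emph{On the irreducibility of certain trinomials and quadrinomials}, Math. Scand. 8 (1960).
\bibitem{Mc} C.~McMullen, \emph{Polynomial invariants for fibered $3$-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).
\bibitem{S65} A.~Schinzel, \emph{On the reducibility of polynomials and in particular of trinomials}, Acta Arith. 11 (1965).
\bibitem{S69} A.~Schinzel, \emph{Reducibility of lacunary polynomials I}, Acta Arith. 16 (1969).
\bibitem{S00} A.~Schinzel, \emph{Polynomials with Special Regard to Reducibility}, with an appendix by U.~Zannier, Cambridge University Press (2000).
\bibitem{SUZ} L.~Szpiro, E.~Ullmo, S.~Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. 127 (1997).
\bibitem{Y} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
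\bibitem{Z} U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. 153 (2010).
\end{thebibliography}
\end{document}
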